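\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\len}[1]{\lVert #1\rVert}
\newcommand{\Ot}{\tilde O}
\newcommand{\Near}{\textnormal{\textsc{Near}}}
\newcommand{\Overflow}{\textnormal{\textsc{Overflow}}}
\newcommand{\Clean}{\textnormal{\textsc{Clean}}}
\newcommand{\Build}{\textnormal{\textsc{Build}}}

\title{Fully Dynamic Approximate Distances for Planar and Minor-Free Graphs in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

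\begin{abstract}
A fully dynamic $(1+\eps)$-approximate distance oracle answers distance queries in an edge-weighted graph whose edges are inserted and deleted. Near-linear-size emulators and distance-approximating minors give such oracles with polylogarithmic time per operation for planar graphs [Chang, Krauthgamer, and Tan, STOC 2022] and for minor-free graphs [Chang and Conroy, 2025]. Both oracles are \emph{offline}: they need the whole sequence of operations in advance. The best online bound is $n^{o(1)}$, for planar graphs [Filtser, Goranci, Patel, and Probst Gutenberg, FOCS 2024].

We give the first online oracle with polylogarithmic update and query time. If the graph stays $K_h$-minor-free and its weights lie between $1$ and $\Phi$, the expected amortized time per operation is $\poly(h,\log n,\log\Phi,\eps^{-1})$. The answers are always correct, and the time bound holds against an adaptive adversary. The oracle is a hierarchy of $O(\log n)$ vertex sparsifiers whose recourse does not multiply from level to level. It computes no embedding and no separator. Instead it adds terminals along randomly chosen walks, and the excluded minor is used only to prove that few terminals are added.
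\end{abstract}

\tableofcontents

\section{Introduction}

Dynamic shortest paths are a main motivation for compressing distances in planar and minor-free graphs. Let $G$ be an undirected edge-weighted graph on a fixed set of $n$ vertices. A \emph{fully dynamic $(1+\eps)$-approximate distance oracle} supports edge insertions, edge deletions, and queries. A query names two vertices $u,v$ and must return a value between $d_G(u,v)$ and $(1+\eps)\,d_G(u,v)$.

For planar graphs the problem has been studied for three decades. Up to logarithmic factors, Klein and Subramanian~\cite{KS98} obtained time $n^{2/3}$ per operation, and Abraham, Chechik, and Gavoille~\cite{ACG12} obtained $n^{1/2}$. Abraham et al.~\cite{ACD16} reached polylogarithmic time when only weights change and the metric stays within a polylogarithmic factor of the initial one. Abboud and Dahlgaard~\cite{AD16} singled out polylogarithmic time as a major goal. They also gave conditional lower bounds for exact distances, which leave the approximate problem open.

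Recent progress comes from \emph{vertex sparsifiers}, small graphs that preserve the distances among a set of terminals. Chang, Krauthgamer, and Tan~\cite{CKT22} built planar $(1+\eps)$-emulators of near-linear size. Chang and Conroy~\cite{CC25} built $(1+\eps)$-distance-approximating minors of near-linear size for all minor-free graphs. By the framework of Chen et al.~\cite{CGH20}, both yield polylogarithmic \emph{offline} oracles. Filtser, Goranci, Patel, and Probst Gutenberg~\cite{FGPP24} made the planar emulator dynamic and obtained a deterministic online oracle with amortized time $n^{o(1)}$. To our knowledge this remains the best online bound; see~\cite[Table~1]{KW26}. This leaves the following question.
\begin{quote}
\emph{Can $(1+\eps)$-approximate distances in a fully dynamic planar graph, or even a minor-free graph, be maintained online in polylogarithmic time per operation?}
\end{quote}

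\subsection{Main Results}

We answer the question affirmatively for every excluded minor.

\begin{theorem}\label{thm:main}
Let $h$ and $\eps_0\in(0,1)$ be given. Let $G$ be an $n$-vertex graph that undergoes edge insertions and deletions, and that at all times is $K_h$-minor-free with integer weights between $1$ and $\Phi$. There is a randomized online $(1+\eps_0)$-approximate distance oracle for $G$ that performs initialization and any $\tau$ updates and queries in expected total time
\[
(n+\tau)\cdot\poly(h,\log n,\log\Phi,\eps_0^{-1}).
\]
Its answers are always correct, and it uses space $n\cdot\poly(h,\log n,\log\Phi,\eps_0^{-1})$. The time bound holds even if each operation is chosen with knowledge of all earlier random choices. A query can also report a walk of the returned length, in $\poly(h,\log n,\log\Phi,\eps_0^{-1})$ time per edge.
\end{theorem}

The theorem is new already for planar graphs, where insertions need not respect any embedding. The dependence on $h$ is polynomial, so the time is also polylogarithmic for graphs of polylogarithmic genus or treewidth. The proof uses neither the graph minor structure theorem nor the path separators of~\cite{AG06}.

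\begin{remark}
Our oracle is randomized, whereas that of~\cite{FGPP24} is deterministic. Queries as well as updates are amortized. The degree of the polynomial is a large absolute constant, which we have not optimized.
\end{remark}

\paragraph{Applications.}
In an unweighted graph, take $\eps_0=1/(r+1)$ and round the answers down. This maintains all distances up to $r$ \emph{exactly}, in amortized time $\poly(r,h,\log n)$. One can also maintain the approximate distance from a query vertex to a changing set of marked vertices. To do so, scale all weights by $\lceil1/\eps_0\rceil$ and join one new vertex to the marked vertices by unit edges. The resulting graph is $K_{h+1}$-minor-free, so Theorem~\ref{thm:main} applies.

\subsection{Technical Overview}

In this overview, ``few'' means polylogarithmically many.

\paragraph{Review: a hierarchy of sparsifiers.}
As in~\cite{CGH20,FGPP24}, we keep terminal sets $V=T_0\supseteq T_1\supseteq\dots\supseteq T_L$ of decreasing size, and graphs $G_i$ that approximate distances on $T_i$. The graph $G_i$ is computed from $G_{i-1}$, and smaller levels are rebuilt more often. The obstacle is \emph{recourse}. If one change to $G_{i-1}$ causes $c$ changes to $G_i$, an update causes $c^L$ changes at the top. Rebuilding costs about $n^{1/L}$ per update. For $c\ge2$, every choice of $L$ gives time $2^{\Omega(\sqrt{\log n})}$. Hierarchies that avoid this blowup are known for connectivity~\cite{MP25} and for incremental distances with polylogarithmic stretch~\cite{FNP23}.

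We do not bound the changes to $G_i$ in terms of the changes to $G_{i-1}$. Every edge of $G_i$ is a walk in $G$, which we call a route. A route survives when the lower-level edges used to build it are replaced. We count the routes of each level by a direct argument about $G$.

\paragraph{The key idea: blockers.}
Call a walk tame with respect to a set $B$ if it consists of few parts, each of which is a single edge or is short compared with its distance to $B$. We prove that for every vertex set $A$ of a minor-free graph there is a much smaller \emph{blocker} $B$, such that every vertex reaches only few vertices of $A$ by tame walks. If all routes between vertices of $A$ were tame, then a deleted edge would lie on routes for only few pairs of terminals.

\paragraph{Random promotion.}
We never compute $B$. When a search finds too many vertices, we choose one of the walks it found at random, and turn few well-spaced points of that walk into terminals. With a small probability we do the same to each newly built route. If the chosen walk is not tame, this halves the distance from some vertex of $B$ to the terminals. That can happen only $O(|B|\log(n\Phi))$ times, which bounds both the oversized searches and the routes that are not tame. A union bound over all sets $B$ handles the adaptive adversary.

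\paragraph{Keeping routes simple.}
Few points suffice only if a route has few parts, but each route is assembled from many routes of the level below. We therefore rescan every new walk. Whenever it comes much closer to a terminal than the distance it has travelled, we detour to that terminal and start a new route. This costs a factor $1+O(\eps)$ in length. It resets the number of parts to a bound that does not depend on the level.

\paragraph{Sources of the ideas.}
Detouring paths to limit their interaction is the main technique of~\cite{CC25}. Our rule for when to detour resembles the analysis of the Thorup--Zwick emulator~\cite{TZ06}. Working at a resolution proportional to the distance from the updates appears in~\cite{ACG12}. The blocker is a weighted, multi-scale relative of the projection closure of Drange et al.~\cite{DDF16}. Its construction combines the separator arguments of~\cite{AST90,PRS94}, overlapping ball growing~\cite{AP90}, and a discrete form of the quasihyperbolic metric~\cite{GP76}. Analyzing a local rule against a solution that is never computed follows Brodal and Fagerberg~\cite{BF99}.

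\paragraph{Paper Outline.}
Section~\ref{S:framework} describes the oracle and derives Theorem~\ref{thm:main} from four lemmas. The Blocker Lemma, the Stretch Lemma, and the Epoch Lemma are proved in Sections~\ref{S:blocker}, \ref{S:stretch}, and~\ref{S:epoch}. Section~\ref{S:fast} proves the Time Lemma.

\section{Preliminaries}\label{S:prelim}

Logarithms are binary unless a base is shown. We write $\len P$ for the length of a walk $P$, and $P[x:y]$ for the subwalk between two given positions. A single vertex is a walk of length $0$. The distance between two vertex sets, or walks, is the least distance between their vertices.

\paragraph{An apex.}
We add a vertex $o$ and join it to all other vertices by permanent edges of weight $n\Phi$. The graph is now connected and has diameter at most $D:=2n\Phi$. Finite distances are unchanged. Two original vertices are disconnected in the input exactly when their $(1+\eps_0)$-approximate distance is at least $D$. We increase $n$ and $h$ by one, and from now on $G$ includes $o$. Put $\lambda:=\lceil\log(8D)\rceil$, so that $\lambda\ge\log n$.

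\begin{observation}\label{obs:halve}
A nonincreasing quantity with values in $\{0\}\cup[1,D]$ drops from a positive value to at most half of that value at most $\lambda$ times.
\end{observation}

The notation $\Ot(\cdot)$ hides factors $\poly(h,\lambda,\eps_0^{-1})$. The notation $O(\cdot)$ hides only absolute constants.

\paragraph{Two standard facts.}
A simple $K_h$-minor-free graph on $N$ vertices has $O(Nh\sqrt{\log h})=O(h^2N)$ edges~\cite{Kos84,Tho84}. A nonnegative supermartingale that starts at $1$ ever reaches the value $z$ with probability at most $1/z$ (Ville's inequality).

\section{A framework for dynamic distance oracles}\label{S:framework}

\subsection{Ingredients: blockers, routes, and bundles}

\begin{definition}
Let $B$ be a nonempty vertex set. A walk $Q$ is \emph{$B$-short} if $\len Q\le d(Q,B)/4$. A walk is \emph{$(B,\rho)$-tame} if
\begin{itemize}
\item it is a concatenation of at most $\rho$ parts, each a single edge or a $B$-short walk, and
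\item no vertex on it, except possibly in the last position, lies in $B$.
\end{itemize}
\end{definition}

Subwalks and reversals of $B$-short walks are $B$-short.

\begin{lemma}[Blocker Lemma]\label{lem:blocker}
For every integer $\rho\ge1$ and $\delta\in(0,1]$ there is an integer $\sigma=O(h^2\rho^3\lambda^5/\delta)$ with the following property. Let $F$ be a $K_h$-minor-free graph on $n$ vertices, with weights at least $1$ and diameter at most $D$, and let $A\subseteq V(F)$. Then there is a nonempty set $B$ with $|B|\le1+\delta|A|$ such that, for every vertex $x$, the set
\[
\Lambda(x):=\{b\in A:\text{ there is a $(B,\rho)$-tame walk from $x$ to $b$}\}
\]
has size at most $\sigma$.
\end{lemma}

\paragraph{Parameters.}
Let $c$ be a sufficiently large absolute constant. Define, in this order,
\begin{gather*}
L:=\lceil\log n\rceil,\qquad \eps:=\frac{\eps_0}{12L},\qquad J:=\lceil\log_{1+\eps}(4D)\rceil,\qquad g:=144L\lambda^2,\qquad H:=(J+1)g,\\
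M:=\lceil cLH\lambda^2/\eps\rceil,\qquad \rho:=6M,\qquad \delta:=\frac1{24\cdot89\,\lambda ML}.
\end{gather*}
Let $\sigma$ be given by Lemma~\ref{lem:blocker} for these $\rho$ and $\delta$. Finally put
\[
\Gamma:=ch^2\sigma^2J,\qquad q:=\frac1{48\,\Gamma ML}.
\]
All these parameters and their reciprocals are $\Ot(1)$.

\paragraph{Levels and epochs.}
We maintain sets $V(G)=T_0\supseteq T_1\supseteq\dots\supseteq T_L\ni o$. The vertices of $T_i$ are the \emph{terminals} of level $i$, and we write
\[
R_i(y):=d_G(y,T_i).
\]
To \emph{promote} a vertex to level $i$ is to add it to $T_1,\dots,T_i$.

Let $m_i:=2^{L-i}$. The operations are grouped into \emph{phases} of $m_0$ operations, and each phase starts from scratch. For $i\ge1$, a phase is divided into \emph{level-$i$ epochs} of $m_i$ consecutive operations. At the start of such an epoch we set $T_i:=\{o\}$ and discard all other data of level $i$. During the epoch, $T_i$ and $T_{i-1}$ only grow.

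\paragraph{Routes.}
Level $i$ stores a multigraph $G_i$ on $T_i$, with distance function $d_i$. Its edges are called \emph{routes}. Each route is a walk in the current graph $G$, and its weight is the length of that walk. Hence $d_i\ge d_G$. We set $G_0:=G$. In a concatenation of routes, the ends of the routes are called \emph{junctions}.

A route of level $i\ge1$ is stored as a concatenation of single edges and subwalks called \emph{cells}. It starts and ends with a single edge, and no two single edges are consecutive. Thus every interior vertex lies in a cell. Each cell $Q$ has a \emph{marker} $y\in Q$ and a fixed \emph{radius} $\rad(Q)$. At the time the cell is created,
\begin{equation}\label{eq:cell}
0<R_i(y)\le\rad(Q)\le2R_i(y)\qquad\text{and}\qquad \len Q\le\rad(Q)/2^{12}.
\end{equation}

\paragraph{Witnesses and offers.}
Fix $i\ge1$. A walk in $G_{i-1}$ is \emph{free} if none of its junctions, except possibly the last, is in $T_i$. The vertices of $T_{i-1}\setminus T_i$ are the \emph{witnesses} of level $i$. A witness is either \emph{clean} or \emph{dirty}, and it starts dirty.

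A clean witness $z$ has examined all vertices that it reaches by free walks of at most $H$ routes. For each such vertex in $T_i$ it stores a shortest such walk, called an \emph{exit}. At each such vertex outside $T_i$, including $z$ itself, it is \emph{registered}. When a vertex $u$ enters $T_i$, or a route of $G_{i-1}$ incident to $u$ appears or disappears, all witnesses registered at $u$ become dirty and lose their stored data. So the data of a clean witness is always up to date.

An \emph{offer} of level $i$ is a walk $W$ in $G_{i-1}$ with distinct ends $a,b\in T_i$ and $\len W\le4D$, of one of two forms:
\begin{itemize}
\item a single route of $G_{i-1}$, or
\item the reversal of one exit of a clean witness, followed by another exit of that witness.
\end{itemize}
Its \emph{key} is $(\{a,b\},\lceil\log_{1+\eps}\len W\rceil)$. Each pair $\{a,b\}$ has at most $J+1$ keys.

\paragraph{Bundles.}
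Each key owns at most one \emph{bundle} at a time. A bundle is a sequence of level-$i$ routes that forms a walk from $a$ to $b$, and $G_i$ consists of the routes of all bundles. A bundle is built from an offer, but it remains when that offer disappears. Within an epoch, it is destroyed only if an edge of $G$ on it is deleted or one of its routes fails an inspection, as defined below.

Level $i$ is \emph{settled} if all its witnesses are clean and every key that has an offer has a bundle. Level $0$ is always settled. Level $i$ is \emph{ready} if its witnesses are clean and all lower levels are settled.

\subsection{Constructing the oracle}\label{SS:algorithm}

\begin{center}
\fbox{\parbox{0.94\linewidth}{
\textbf{An update or query on vertices $u,v$.}
Reset the levels whose epoch starts now. Promote $u$ and $v$ to level $L$. Then apply the update, if there is one; a deletion destroys every bundle that contains the deleted edge.

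\smallskip
While some level is not settled, let $i$ be the lowest such level and run one \emph{task}. If level $i$ has a dirty witness $z$, the task is $\Clean_i(z)$. Otherwise it is $\Build_i(W)$, for an offer $W$ whose key has no bundle.

\smallskip
Finally, for a query, return $d_L(u,v)$.}}
\end{center}

The tasks use the procedures below. To \emph{abort} means to abandon the entire current task, including all pending calls, and return to the loop. A promotion or destruction made just before the abort stays in effect.

\paragraph{$\Near_i(y)$: finding a nearby terminal.}
This is called only when level $i$ is ready. Start with the trivial walk at $y$. For $j=1,\dots,i$, do the following.
\begin{enumerate}
\item Keep each current walk that ends in $T_j$. Replace every other walk by its extensions along all level-$j$ exits of its last vertex.
\item Among walks with the same last vertex, keep only a shortest one.
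\item If at least $2\sigma$ walks remain, call $\Overflow_j$ on $2\sigma$ of them.
\end{enumerate}
Return a shortest remaining walk.

\paragraph{Inspecting a route.}
A route of level $k\ge1$ \emph{passes inspection} if $\len{\Near_k(y)}\ge\rad(Q)/64$ for each of its cells $Q$, where $y$ is the marker of $Q$. If it fails, we destroy its bundle and abort. Routes of level $0$ always pass.

\paragraph{$\Overflow_i$: handling an oversized search.}
The input is a set of $2\sigma$ walks from one vertex to distinct vertices of $T_{i-1}$. Each walk consists of at most $2LH$ routes of levels below $i$, and only its last junction can be in $T_i$.

Inspect all routes on these walks. If all pass, choose one of the walks uniformly at random. Promote to level $i$ all its markers and junctions that are outside $T_i$, and abort.

\paragraph{$\Clean_i(z)$: cleaning a witness.}
\begin{enumerate}
\item Run breadth-first search from $z$ along free walks of at most $2H$ routes. As soon as it finds $2\sigma$ vertices other than $z$, call $\Overflow_i$ on the walks to them.
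\item Run Dijkstra's algorithm from $z$ in $G_{i-1}$, comparing paths first by length and then by number of routes. Stop at the first extracted vertex that is in $T_i$ or whose path $P$ has $g$ routes.

Suppose this vertex is not in $T_i$. Group the first $g$ junctions of $P$ by $\lfloor\log_{9/8}s\rfloor$, where $s$ is the length of $P$ from that junction to its end. Promote one member of a largest group to level $i$, and abort. We call this a \emph{density promotion}.
\item Compute the exits of $z$ by $H$ rounds of Bellman--Ford. Register $z$, record its offers, and declare it clean.
\end{enumerate}

\paragraph{$\Build_i(W)$: building a bundle.}
Let $a,b$ be the ends of $W$. First inspect all routes of $W$, and from then on view $W$ as a walk in $G$. If $W$ is a single edge, that edge is the bundle. Otherwise we use two subroutines.

Let $Z$ be a walk from a vertex $v\notin T_i$ to $T_i$. A \emph{step} along $Z$ removes from $Z$ its longest prefix of length at most $\len{\Near_i(v)}/2^{12}$, together with the next edge. The prefix becomes a cell with marker $v$ and radius $\len{\Near_i(v)}$.

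The \emph{connector} of a vertex $y\notin T_i$ is obtained as follows. Set $Z:=\Near_i(y)$. While the first vertex $v$ of $Z$ is not in $T_i$, replace $Z$ by $\Near_i(v)$ if that is shorter, and then take a step along $Z$. The connector is the concatenation of the removed cells and edges.

Now remove the first edge of $W$, and take steps along the rest until reaching $b$. Go through the resulting markers in order. Declare a marker $y$ to be a \emph{cut} if
\begin{equation}\label{eq:cut}
\len{\Near_i(y)}\le\eps\,\len{W[y':y]},
\end{equation}
where $y'$ is the previous cut, or $a$ if there is none. Let $y_1,\dots,y_k$ be the cuts and $C_1,\dots,C_k$ their connectors. Put $y_0:=a$ and $y_{k+1}:=b$, and let $C_0,C_{k+1}$ be trivial. The bundle consists of the routes
\[
\operatorname{reverse}(C_j)\circ W[y_j:y_{j+1}]\circ C_{j+1},\qquad j=0,\dots,k.
\]
After installing a bundle, flip a coin. With probability $q$, promote all markers of the bundle to level $i$.

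\subsection{Analysis of the oracle}

\begin{lemma}[Stretch Lemma]\label{lem:stretch}
The following hold for all outcomes of the random choices.
\begin{itemize}
\item \textnormal{[Distances.]} If levels $0,\dots,i$ are settled, then $d_i(a,b)\le e^{6\eps i}d_G(a,b)$ for all $a,b\in T_i$.
\item \textnormal{[Nearest terminal.]} If level $i$ is ready and $\Near_i(y)$ does not abort, it returns a walk from $y$ to $T_i$ of length at most $2R_i(y)$.
\item \textnormal{[Few cells.]} Cells satisfy \eqref{eq:cell} when created. Every route has $O(\lambda/\eps)$ cells, and every bundle has at most $M$ cells.
\end{itemize}
\end{lemma}

The promotions made by $\Overflow_i$, by step~2 of $\Clean_i$, and by the coin of $\Build_i$ are called the \emph{own promotions} of level $i$.

\begin{lemma}[Epoch Lemma]\label{lem:epoch}
Fix a level-$i$ epoch and condition on everything before it. With probability at least $1-3n^{-8}$, the following hold at every moment of the epoch.
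\begin{itemize}
\item \textnormal{[Few promotions.]} The own promotions of level $i$ in this epoch have added at most
\[
\frac{|T_{i-1}|+m_i}{8L}+89\lambda M
\]
vertices to $T_i$.
\item \textnormal{[Few bundles.]} Level $i$ has built $\Ot(|T_{i-1}|+m_i)$ bundles in this epoch.
\end{itemize}
\end{lemma}

Neither bound involves the number of changes to $G_{i-1}$. This is why recourse does not multiply.

\begin{lemma}[Time Lemma]\label{lem:time}
Suppose that throughout a phase, for every $i\ge 1$, we have $|T_i|=\Ot(m_i)$ and each level-$i$ epoch builds $\Ot(m_i)$ bundles. Then the phase takes time $\Ot(n)$. A walk realizing an answer can be listed in time $\Ot(1)$ per edge.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A query is answered when all levels are settled and $u,v\in T_L$. By Lemma~\ref{lem:stretch}, the answer lies between $d_G(u,v)$ and $e^{\eps_0/2}d_G(u,v)\le(1+\eps_0)d_G(u,v)$.

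A phase contains at most $2m_0\le4n$ epochs. So with probability at least $1-12n^{-7}\ge1/2$, the conclusion of Lemma~\ref{lem:epoch} holds for all of them. Assume this, and fix a moment of the phase. Let $\kappa$ be the largest value that any ratio $|T_i|/m_i$, $0\le i\le L$, has taken so far.

For $i\ge1$, each vertex of $T_i$ is $o$, or was named in an operation of the current level-$i$ epoch, or was added during that epoch by an own promotion of some level $j\ge i$. The epoch contains $2^{j-i}$ level-$j$ epochs, and in each of them $|T_{j-1}|\le2\kappa m_j$. Hence at all times so far
\[
|T_i|\le1+2m_i+\sum_{j=i}^L2^{j-i}\Bigl(\frac{(2\kappa+1)m_j}{8L}+89\lambda M\Bigr)
\le m_i\Bigl(3+\frac{2\kappa+1}8+178\lambda M\Bigr).
\]
Also $|T_0|\le m_0$. Therefore $\kappa\le3+(2\kappa+1)/8+178\lambda M$, which gives $\kappa=O(\lambda M)$. Together with [few bundles], this verifies the hypothesis of Lemma~\ref{lem:time}. The phase thus takes time $\Ot(n)$.

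If a phase exceeds this time budget, we abandon it and start a new phase on the current graph, beginning with the pending query if there is one. Whatever happened earlier, a phase is abandoned with probability at most $1/2$. The expected number of phases is therefore $O(1+\tau/n)$, and each uses time and space $\Ot(n)$.
\end{proof}

\section{Proof of Lemma~\ref{lem:blocker}: Blockers}\label{S:blocker}

We first treat walks of bounded length. We then apply that result repeatedly, with different weights on the same graph.

\subsection{Walks of bounded length}

In this subsection $F$ is a $K_h$-minor-free graph on $n$ vertices with arbitrary nonnegative weights. Fix $A\subseteq V(F)$ and $r\ge1$. Put $\mu(U):=|U\cap A|$ and $\gamma:=1/(15\lambda)$.

\begin{claim}\label{clm:split}
Every $U\subseteq V(F)$ with $\mu(U)>0$ has subsets $Z,U_1,U_2$ such that:
\begin{enumerate}
\item[(a)] $Z$ is the union of at most $h^2$ paths, each of length $O(r\lambda^2)$;
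\item[(b)] $\mu(U_1),\mu(U_2)\le\frac45\mu(U)$ and $\mu(U_1)+\mu(U_2)\le(1+\gamma)\mu(U)$;
\item[(c)] every ball of radius $r$ in $F[U\setminus Z]$ is contained in $U_1$ or in $U_2$.
\end{enumerate}
\end{claim}

\begin{proof}
We maintain a partition of $U$ into an active set $Y$, a retired set $X$, and connected, pairwise adjacent \emph{branch sets}. There are always fewer than $h$ branch sets, since they form a clique minor. We also maintain a set $X^+\supseteq X$. Initially $Y=U$ and $X=X^+=\emptyset$. Let $r^*:=2r(\lceil\log_{1+\gamma}n\rceil+2)=O(r\lambda^2)$.

While $\mu(Y)>\frac34\mu(U)$, pick any $v\in Y$. Call $\{v\}$ and the branch sets \emph{sources}. For a source $C$, let $N_t(C)$ be the set of vertices of $Y$ within distance $t$ of $C$ in $F[Y\cup C]$. There are two cases.

\emph{Case 1: $\mu(N_{r^*}(C))>\mu(U)/2$ for every source $C$.} Then $N_{r^*}(\{v\})$ meets $N_{r^*}(C)$ for each branch set $C$. So $F[Y]$ has a path of length at most $2r^*$ from $v$ to a neighbor of $C$. Remove $v$ and these paths from $Y$, and make their union a new branch set.

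\emph{Case 2: $\mu(N_{r^*}(C))\le\mu(U)/2$ for some source $C$.} There is $t\in\{0,2r,\dots,r^*-2r\}$ with $\mu(N_{t+2r}(C))\le(1+\gamma)\mu(N_t(C))$. Indeed, otherwise $\mu(N_{2r}(C))\ge1$, and repeated growth gives $\mu(N_{r^*}(C))>n$. Add $C\cup N_{t+2r}(C)$ to $X^+$, and move $C\cup N_t(C)$ to $X$.

Each iteration shrinks $Y$, or leaves it unchanged and removes a branch set. So the process ends. Let $Z$ be the union of the final branch sets, and put $U_1:=X^+$ and $U_2:=Y$. Property (a) holds by construction.

Before the last iteration $\mu(U\setminus Y)<\mu(U)/4$, and that iteration moves at most $\mu(U)/2$ from $Y$ to $X$. Thus $\mu(X)\le\frac34\mu(U)$. The retired sets $N_t(C)$ are disjoint, so $\mu(X^+)\le(1+\gamma)\mu(X)$. Since $\gamma\le1/15$, property (b) follows.

For (c), a ball that avoids $X$ lies in $Y$. Suppose a ball meets $X$, and let $y$ be one of its vertices in $Y$. There is a path of length at most $2r$ from $y$ to some $x\in X$, whose other vertices lie in the final set $Y$. These vertices were active in the iteration that retired $x$. In that iteration $x\in C\cup N_t(C)$, so $y\in N_{t+2r}(C)\subseteq X^+$.
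\end{proof}

\begin{claim}\label{clm:divide}
For every $\eta\in(0,1]$ there are a set $S$ with $|S|\le\eta|A|$ and sets $K(x)$, $x\in V(F)$, of size $O(h^2r\lambda^3/\eta)$, with the following property. Every walk of length at most $r$ from $x$ to a vertex $b\in A\setminus K(x)$ passes within distance $1/4$ of a vertex of $S\setminus\{b\}$.
\end{claim}

\begin{proof}
Fix $\theta\ge1$. Start from $U=V(F)$ and apply Claim~\ref{clm:split} recursively to $U_1$ and $U_2$, stopping when $\mu(U)\le\theta$. By (b), every node that is split has depth less than $4\lambda$, and the nodes of one depth have total $\mu$-value at most $(1+\gamma)^{4\lambda}|A|\le2|A|$. So at most $8\lambda|A|/\theta$ nodes are split.

At each split node, choose $O(h^2r\lambda^2)$ \emph{portals} greedily along the paths of $Z$, so that every vertex of $Z$ is within distance $1/4$ of a portal. Let $S$ be the set of all portals. A suitable $\theta=O(h^2r\lambda^3/\eta)$ gives $|S|\le\eta|A|$.

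Given $x$, descend from the root. At a split node, stop if $x\in Z$. Otherwise move to a child that contains the radius-$r$ ball of $x$ in $F[U\setminus Z]$. Let $K(x)$ consist of the portals of the visited nodes, together with $A\cap U$ if we reach a leaf $U$. This set has the claimed size.

A walk of length at most $r$ from $x$ is contained in each visited node until it first meets a set $Z$. If it meets none, it lies in the leaf, and so its end $b\in A$ is in $K(x)$. Hence for $b\notin K(x)$ it meets some $Z$, and passes within distance $1/4$ of a portal in $K(x)$. That portal is different from $b$.
\end{proof}

\subsection{Tame walks}

\begin{proof}[Proof of Lemma~\ref{lem:blocker}]
Let $w$ and $d$ be the weights and distances of $F$, and put $I:=2\rho\lambda+1$. Let $B_0$ consist of any one vertex. For $k=0,\dots,I-1$, define new edge weights
\[
\omega_k(uv):=\min\Bigl\{1,\ \frac{w(uv)}{d(\{u,v\},B_k)}\Bigr\},
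\]
with value $1$ if the denominator is zero. Apply Claim~\ref{clm:divide} to these weights with $r=\rho$ and $\eta=\delta/I$, obtaining $S_k$ and $K_k(\cdot)$. Set $B_{k+1}:=B_k\cup S_k$.

The set $B:=B_I$ has size at most $1+\delta|A|$. The set $\bigcup_kK_k(x)$ has size $O(I^2h^2\rho\lambda^3/\delta)=O(h^2\rho^3\lambda^5/\delta)$. It remains to show that it contains $\Lambda(x)$.

Suppose that $P$ is a $(B,\rho)$-tame walk from $x$ to some $b\in A\setminus\bigcup_kK_k(x)$. Call the $B$-short parts of $P$, and the ends of its single-edge parts, \emph{blocks}. There are at most $2\rho$ blocks, they are all $B$-short, and they cover the vertices of $P$.

Fix $k$. Since $B_k\subseteq B$, every part of $P$ has $\omega_k$-length at most $1$. So $P$ has $\omega_k$-length at most $\rho$. By Claim~\ref{clm:divide}, there is a path $\pi$ of $\omega_k$-length at most $1/4$ from some $y\in P$ to some $p\in S_k\setminus\{b\}$.

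We have $y\notin B_k$. Otherwise all edges at $y$ have $\omega_k$-weight $1$, so $p=y$, while tameness forces $y=b$. Thus $\Delta:=d(y,B_k)>0$. Every edge $e$ of $\pi$ has $\omega_k(e)<1$, and so satisfies $w(e)\le\omega_k(e)(\Delta+\len\pi)$, where $\len\pi$ is measured with $w$. Summing over $\pi$ gives $\len\pi\le\Delta/3$.

Let $Q$ be a block containing $y$. Then $\Delta\le d(Q,B_k)+\len Q\le\frac54d(Q,B_k)$. Hence $d(Q,B_k)>0$ and
\[
d(Q,B_{k+1})\le\Delta/3\le d(Q,B_k)/2.
\]
So each of the $I$ rounds halves the distance from some block to the current set $B_k$. By Observation~\ref{obs:halve} this happens at most $2\rho\lambda<I$ times, a contradiction.
\end{proof}

\section{Proof of Lemma~\ref{lem:stretch}: Stretch}\label{S:stretch}

We use induction on $i$. Along the way we prove that, if levels $0,\dots,i$ are settled, then
\begin{equation}\label{eq:level}
d_i(a,b)\le e^{6\eps}d_{i-1}(a,b)\qquad\text{for all }a,b\in T_i.
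\end{equation}
This implies [distances]. Assume everything is proved for the levels below $i$. When those levels are settled, $d_{i-1}\le2d_G\le2D$ on $T_{i-1}$.

\begin{claim}\label{clm:hop}
Suppose level $i$ is ready. For $z\in T_{i-1}$ and $b\in T_i\setminus\{z\}$ there is a nontrivial walk $W$ in $G_{i-1}$ from $z$ to some $t\in T_i$, with at most $H$ routes and no interior junction in $T_i$, such that
\[
\len W\le(1+3\eps)\bigl(d_{i-1}(z,b)-d_{i-1}(t,b)\bigr).
\]
\end{claim}

\begin{proof}
Let $P$ be a shortest path from $z$ to $b$ in $G_{i-1}$ with the fewest routes. If one of the first $H$ junctions after $z$ is in $T_i$, take the prefix up to the first of them.

Otherwise let $\ell_j$ be the length of the first $jg$ routes of $P$. We have $\ell_1\ge1$ and $\ell_{J+1}\le2D<(1+\eps)^J$. So $\ell_{j+1}\le(1+\eps)\ell_j$ for some $1\le j\le J$. Let $u$ and $u'$ be the junctions after $jg$ and $(j+1)g$ routes. Then $u$ is a clean witness, and $P[u:u']$ is a shortest path with the fewest possible routes, namely $g$.

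Step~2 of $\Clean_i(u)$ therefore extracted a terminal $t\in T_i$ no later than it would have extracted $u'$. So there is a free walk from $u$ to $t$ with at most $g$ routes and length at most $\len{P[u:u']}\le\eps\ell_j$. Let $W$ be $P[z:u]$ followed by this walk. It has at most $H$ routes and length at most $(1+\eps)\ell_j$. Also $d_{i-1}(z,b)-d_{i-1}(t,b)\ge(1-\eps)\ell_j$. The claim follows since $(1+\eps)/(1-\eps)\le1+3\eps$.
\end{proof}

\subsection{[Nearest terminal] property}

Let $b\in T_i$ be nearest to $y$. We show for $j=0,\dots,i-1$ that after round $j$ of $\Near_i(y)$, some current walk $P$, with last vertex $z$, satisfies
\[
\len P+d_j(z,b)\le e^{6\eps j}R_i(y).
\]
This is clear for $j=0$. Suppose it holds after round $j-1$, where $1\le j\le i$. If $z\in T_j$, then $P$ is kept. Otherwise Claim~\ref{clm:hop} at level $j$ gives a free walk from $z$ to some $t\in T_j$, and the exit from $z$ to $t$ is no longer. In both cases, after round $j$ some walk $P'$ with last vertex $t$ satisfies
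\[
\len{P'}\le\len P+e^{6\eps}\bigl(d_{j-1}(z,b)-d_{j-1}(t,b)\bigr).
\]
For $j<i$, adding \eqref{eq:level} for the pair $t,b$ gives the invariant. For $j=i$ we get $\len{P'}\le e^{6\eps i}R_i(y)\le2R_i(y)$.

\begin{observation}\label{obs:pass}
When a route of level $k$ passes inspection, each of its cells $Q$, with marker $y$, satisfies $R_k(y)\ge32\len Q$ and $R_k(y)>0$. In particular, no interior vertex of the route is in $T_k$.
\end{observation}

\begin{proof}
By [nearest terminal] at level $k$, we have $R_k(y)\ge\rad(Q)/128$. Also $\rad(Q)>0$ and $\len Q\le\rad(Q)/2^{12}$.
\end{proof}

\subsection{[Few cells] property}

Consider $\Build_i(W)$ after the inspections. By Observation~\ref{obs:pass} at level $i-1$ and the definition of an offer, no interior vertex of $W$ is in $T_i$.

By [nearest terminal], a step from $v\notin T_i$ creates a cell that satisfies \eqref{eq:cell}. The cell is shorter than $R_i(v)$, so it contains no terminal and the next edge exists. The step advances by more than $\len{\Near_i(v)}/2^{12}$.

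\emph{Connectors.} Before each step we have $\len Z\le\len{\Near_i(v)}$. So a step shrinks $\len Z$ by a factor at most $1-2^{-12}$, and a connector has $O(\lambda)$ cells. Replacements only shorten $Z$, so the connector of $y$ has length at most $\len{\Near_i(y)}$.

\emph{One route.} Let $y'$ be a cut or $a$. Let $y$ be a later marker of $W$ that precedes the next cut. Then \eqref{eq:cut} fails at $y$, so the step from $y$ multiplies the length travelled since $y'$ by more than $1+\eps/2^{12}$. This length lies between $1$ and $4D$. Hence there are $O(\lambda/\eps)$ such markers. Counting its two connectors, a route has $O(\lambda/\eps)$ cells. This argument does not use the number of cells at level $i-1$, so the constant does not depend on $i$.

\emph{The whole bundle.} The offer $W$ has at most $2H$ routes of level $i-1$, and thus $O(H\lambda/\eps)$ junctions and old cells. By Observation~\ref{obs:pass}, every vertex $v$ of an old cell $Q$ has $R_i(v)\ge R_{i-1}(v)\ge31\len Q$. So only $O(1)$ steps start inside $Q$. Therefore $W$ receives $O(H\lambda/\eps)$ new cells. With the connectors, the bundle has $O(H\lambda^2/\eps)\le M$ cells.

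\subsection{[Distances] property}

By \eqref{eq:cut}, the connectors of a bundle built from $W$ have total length at most $\eps\len W$. So the bundle has length at most $(1+2\eps)\len W$. It is therefore at most $(1+2\eps)(1+\eps)$ times as long as any offer with the same key.

Let $a\ne b$ be in $T_i$, and apply Claim~\ref{clm:hop} with $z=a$. The resulting walk has length at most $4D$, and its end $t$ is strictly closer to $b$ than $a$ is. If the walk is a single route, it is an offer. Otherwise any interior junction is a clean witness, whose exits to $a$ and $t$ form an offer that is no longer. Level $i$ is settled, so the key of this offer has a bundle. Thus
\[
d_i(a,t)\le(1+\eps)(1+2\eps)(1+3\eps)\bigl(d_{i-1}(a,b)-d_{i-1}(t,b)\bigr).
\]
Repeat from $t$ until reaching $b$, and sum. This proves \eqref{eq:level} and completes the proof of Lemma~\ref{lem:stretch}.

\section{Proof of Lemma~\ref{lem:epoch}: One epoch}\label{S:epoch}

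Fix a level-$i$ epoch. Let $G^\circ$ be the graph just before its first operation, with distance function $d^\circ$. The whole analysis takes place in this fixed graph.

\begin{observation}\label{obs:static}
Throughout the epoch, $R_i(y)=d^\circ(y,T_i)$ for all $y$. In particular, $R_i(y)$ never increases. Every edge of $G$ with an end outside $T_i$ is an edge of $G^\circ$.
\end{observation}

\begin{proof}
Both ends of an updated edge enter $T_i$ before the update is applied. So $G$ and $G^\circ$ differ only in edges with both ends in $T_i$. In either graph, a shortest path to $T_i$ uses no such edge.
\end{proof}

\subsection{Random promotions}

Let $B$ be any nonempty vertex set. A set $Y$ of vertices outside $T_i$ is \emph{$B$-bad}, at a given moment, if
\[
d^\circ(y,B)<R_i(y)/4\qquad\text{for some }y\in Y.
\]
A \emph{trial} is either the random choice in a call to $\Overflow_i$ or the coin flip in a call to $\Build_i$. Let $p_j(B)$ be the probability, given the history before the $j$th trial of the epoch, that this trial promotes a $B$-bad set.

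\begin{claim}\label{clm:random}
With probability at least $1-3n^{-8}$, the following hold at all times.
\begin{enumerate}
\item[(a)] For every nonempty set $B$, we have $\sum_jp_j(B)\le20\lambda|B|$.
\item[(b)] If $N$ coins have been flipped, at most $2qN+9\lambda$ of them succeeded.
\end{enumerate}
\end{claim}

\begin{proof}
Fix $B$, and let $X_j$ indicate that trial $j$ promotes a $B$-bad set. If it does, there are a promoted vertex $y$ and a vertex $p\in B$ with $d^\circ(y,p)<R/4$, where $R$ is the value of $R_i(y)$ before the trial. Then $R_i(p)>3R/4$ before the trial and $R_i(p)<R/4$ after it. By Observation~\ref{obs:halve}, $\sum_jX_j\le\lambda|B|$.

The conditional expectation of $e^{-X_j}$ is $1-(1-1/e)p_j(B)\le e^{-p_j(B)/2}$. So $\exp\bigl(\sum_j(p_j(B)/2-X_j)\bigr)$ is a supermartingale. It stays below $e^{9\lambda|B|}$ except with probability $n^{-9|B|}$, and then (a) holds for $B$. Summing over all $B$, the failure probability is at most $\sum_{k\ge1}n^kn^{-9k}\le2n^{-8}$.

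For (b), let $X$ count the successes among the first $N$ flips. Since $1+(e-1)q\le e^{2q}$, the quantity $\exp(X-2qN)$ is a supermartingale. It stays below $e^{9\lambda}$ except with probability $n^{-9}$.
\end{proof}

Assume from now on that (a) and (b) hold. The rest of the proof is deterministic.

Fix a moment of the epoch, and let $A$ be the set $T_{i-1}$ at that moment. It contains every vertex that has been in $T_{i-1}$ or $T_i$ so far in the epoch. Apply Lemma~\ref{lem:blocker} to $G^\circ$ and $A$, obtaining $B$ and $\Lambda(\cdot)$. The set $B$ depends on the random choices, which is harmless because (a) holds for all sets. From here on, shortness and tameness refer to $G^\circ$.

\begin{claim}\label{clm:overflow}
At most $40\lambda|B|$ trials come from $\Overflow_i$. Each promotes at most $M$ vertices.
\end{claim}

\begin{proof}
Consider such a trial. Each of its $2\sigma$ walks has $O(LH\lambda/\eps)\le M$ cells and junctions in total. All their routes have just passed inspection. By Observation~\ref{obs:pass}, only the last vertex of such a walk can be in $T_i$. So the walk lies in $G^\circ$.

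Let $P$ be one of the walks, and suppose that the set it would promote is not $B$-bad. Then every junction outside $T_i$ is outside $B$. A cell $Q$ of level $k<i$ on $P$, with marker $y$, satisfies
\[
d^\circ(y,B)\ge R_i(y)/4\ge R_k(y)/4\ge8\len Q\qquad\text{and}\qquad d^\circ(y,B)>0.
\]
So $Q$ is $B$-short and avoids $B$. Hence $P$ is $(B,\rho)$-tame, and its last vertex lies in $\Lambda(x)$, where $x$ is the common first vertex.

The $2\sigma$ last vertices are distinct, so this applies to at most half of the walks. Thus $p_j(B)\ge1/2$ for this trial, and Claim~\ref{clm:random}(a) gives the bound.
\end{proof}

\subsection{[Few bundles] property}

Call a level-$i$ bundle \emph{bad} if its set of markers is $B$-bad when it is built, and \emph{good} otherwise. The coin flip of a bad bundle has $p_j(B)=q$. So at most $20\lambda|B|/q$ bad bundles have been built.

\begin{claim}\label{clm:good}
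At most $\Gamma(|A|+m_i)$ good bundles have been built.
\end{claim}

\begin{proof}
A bundle that is a single edge has no cells, so it is destroyed only when that edge is deleted. Hence at most $m_i$ bundles consist of a single edge inserted during this epoch. We set these aside. Every other bundle lies in $G^\circ$: either it is a single edge of $G^\circ$, or each of its edges had an end outside $T_i$ when it was built.

Consider a remaining good bundle, built from an offer $W$ with ends $a,b$. By \eqref{eq:cell}, each of its cells $Q$, with marker $y$, satisfies
\begin{equation}\label{eq:good}
d^\circ(y,B)\ge\rad(Q)/8.
\end{equation}
So its cells are $B$-short and avoid $B$. The walk $W$ consists of at most $2M+1$ cells and single edges, and a connector consists of at most $2M$. From a vertex $x$ in a cell we can reach either of $a,b$ by following $W$, after first going back along a connector if necessary. Every vertex of this walk but the last lies in a cell. Therefore:
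\begin{quote}
$(\ast)$ Every vertex in a cell of the bundle has $(B,4M+1)$-tame walks to both $a$ and $b$.
\end{quote}
We count separately the bundles that still exist and the two kinds of destroyed bundles. For any vertex $x$ and at any one moment, at most $\sigma^2(J+1)$ bundles have both ends in $\Lambda(x)$, because each key owns at most one bundle.

\medskip\noindent\textbf{Bundles destroyed by a deletion.}
Unless the bundle is just the deleted edge, some end $x$ of that edge lies in one of its cells. By $(\ast)$, $a,b\in\Lambda(x)$. So each deletion destroys at most $2\sigma^2(J+1)+1$ good bundles. The total is $O(\sigma^2Jm_i)$.

\medskip\noindent\textbf{Bundles destroyed by an inspection.}
Some cell $Q$, with marker $y$, then has $R_i(y)<\rad(Q)/64$. Let $x\in T_i$ satisfy $d^\circ(x,y)=R_i(y)$. When the bundle was built we had $R_i(y)\ge\rad(Q)/2$. So $x$ entered $T_i$ while the bundle existed.

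By \eqref{eq:good}, a shortest path from $x$ to $y$ in $G^\circ$ has distance more than $7\rad(Q)/64$ from $B$. It is therefore $B$-short and avoids $B$. Combined with $(\ast)$, this gives $a,b\in\Lambda(x)$. Charge the bundle to the moment at which $x$ entered $T_i$. Each $x\in A$ is charged at most $\sigma^2(J+1)$ times, so the total is $O(\sigma^2J|A|)$.

\medskip\noindent\textbf{Bundles that still exist.}
We bound the number of their distinct pairs of ends. For each pair choose one bundle, and take the walk $W$ from which it was built. Say that two chosen walks \emph{conflict} if they share a vertex outside $B$.

Suppose $W$ has a vertex $x\notin B$, and let $W'$ conflict with $W$. Follow $W$ from $x$ to a shared vertex outside $B$, and then follow $W'$ to either end. Interior vertices of $W$ and $W'$ avoid $B$, so this walk is $(B,4M+2)$-tame. Thus both ends of $W'$ lie in $\Lambda(x)$. It follows that each chosen walk conflicts with at most $\sigma^2$ others.

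Greedily select a fraction at least $1/(\sigma^2+1)$ of the walks so that no two conflict, and shorten each to a path with the same ends. These paths meet only in vertices of $B$, and such vertices occur only as their ends. They form a subdivision, inside $G^\circ$, of a simple graph whose vertices lie in $A$. That graph is $K_h$-minor-free, so it has $O(h^2|A|)$ edges. Hence there are $O(h^2\sigma^2|A|)$ pairs and $O(h^2\sigma^2J|A|)$ bundles.

\medskip
The counts sum to at most $\Gamma(|A|+m_i)$ when $c$ is large enough.
\end{proof}

The number $N$ of bundles built so far thus satisfies
\begin{equation}\label{eq:N}
N\le20\lambda|B|/q+\Gamma(|A|+m_i)=\Ot(|A|+m_i).
\end{equation}

\subsection{[Few promotions] property}

\begin{claim}\label{clm:density}
Level $i$ has made at most $|A|/(24L)$ density promotions.
\end{claim}

\begin{proof}
Consider a density promotion in $\Clean_i(z)$, with path $P$. No terminal was extracted, so $d_{i-1}(z,T_i)\ge\len P$. Let $u$ be a junction from which $P$ has remaining length $s$. Then $d_{i-1}(u,T_i)\ge s$. The lower levels are settled, so $R_i(u)\ge s/2$ by [distances].

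For the first $g$ junctions we have $1\le s\le2D$. So there are at most $6\lambda$ groups, and the chosen group has at least $g/(6\lambda)$ members. Their values of $s$ lie in an interval $[s_0,9s_0/8)$. Each member $u$ has $R_i(u)\ge s_0/2$ before the promotion and $R_i(u)<s_0/8$ after it. By Observation~\ref{obs:halve}, this happens at most $\lambda$ times to each vertex of $A$. The number of density promotions is therefore at most $6\lambda^2|A|/g=|A|/(24L)$.
\end{proof}

By Claim~\ref{clm:random}(b) and \eqref{eq:N}, at most $40\lambda|B|+2q\Gamma(|A|+m_i)+9\lambda$ coins succeeded. Each promotes at most $M$ vertices. With Claims~\ref{clm:overflow} and~\ref{clm:density}, and since $1\le|B|\le1+\delta|A|$, the own promotions have added at most
\[
89\lambda M+89\lambda M\delta|A|+2q\Gamma M(|A|+m_i)+\frac{|A|}{24L}
\]
vertices. By the choice of $\delta$ and $q$, each of the last three terms is at most $(|A|+m_i)/(24L)$. This completes the proof of Lemma~\ref{lem:epoch}.

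\section{Fast implementation}\label{S:fast}

\begin{proof}[Proof of Lemma~\ref{lem:time}]
\textbf{Walks.}
We store each walk, in both directions, as a persistent balanced binary tree whose leaves are edges of $G$. Each node stores the length of its subwalk. Edge weights are at least $1$ and every walk we handle has length $O(LHD)$, so the trees have depth $\Ot(1)$. Concatenation, and splitting at a given length, take time $\Ot(1)$ and leave the original walks intact. A stored walk can be listed in time $\Ot(1)$ per edge.

Each node keeps a list of its parents, and each route is recorded at its root node. When an edge is deleted, we search upward from its leaves and mark the nodes reached, skipping those marked earlier. This finds all routes that contain the edge. A node is marked at most once, so the cost is charged to its creation.

\medskip\noindent\textbf{Graphs and offers.}
Each vertex of $G_i$ keeps a dictionary of its distinct neighbors, with a heap of parallel routes for each neighbor. Searches use only a shortest route to each neighbor. Offers and bundles are kept in a dictionary indexed by key. Each level also lists its dirty witnesses, and its keys that have an offer but no bundle.

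When a vertex enters $T_i$, we scan its routes in $G_{i-1}$ for new single-route offers. This happens once per vertex in a level-$i$ epoch. Only $\Ot(m_i)$ routes of $G_{i-1}$ exist during the epoch: for $i>1$ by the hypothesis for the enclosing level-$(i-1)$ epoch, and for $i=1$ because $G$ has $O(h^2n)$ edges. So all work on single-route offers costs $\Ot(m_i)$ per epoch.

\medskip\noindent\textbf{Cost of a task.}
The search in $\Clean_i$ stops after $2\sigma$ vertices, and the later steps stay among the vertices it found. So a clean witness has $O(\sigma)$ exits and $O(\sigma^2)$ offers. A call to $\Near_i$ handles $O(\sigma^2)$ walks per round, and takes time $\Ot(1)$ apart from a possible call to $\Overflow$.

A call to $\Overflow_j$ makes $\Ot(1)$ calls to $\Near_k$ with $k<j$. At most one of these calls $\Overflow$ in turn, because $\Overflow$ always aborts. The calls to $\Overflow$ within a task thus form a single chain with decreasing levels. Together with [few cells], this shows that a task takes time $\Ot(1)$. This excludes the scans above and the dirtying of witnesses, which we count next.

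\medskip\noindent\textbf{Dirty witnesses.}
At most $2\sigma$ witnesses are registered at any vertex $u$. To see this, take the one that was cleaned last. At that time it reached all the others through $u$, by free walks of at most $2H$ routes, and its search did not overflow.

In a level-$i$ epoch, $\Ot(m_i)$ vertices become witnesses, $\Ot(m_i)$ vertices enter $T_i$, and $\Ot(m_i)$ routes of $G_{i-1}$ appear or disappear. Each event makes $O(\sigma)$ witnesses dirty, at cost $\Ot(1)$ each.

\medskip\noindent\textbf{Number of tasks.}
Every task cleans a witness, builds a bundle, destroys a bundle, or adds a new vertex to some $T_j$. By the hypothesis and the previous paragraph, level $j$ has $\Ot(m_j)$ such events per epoch. It has $m_0/m_j$ epochs in a phase. So the phase has $\Ot(m_0)=\Ot(n)$ tasks.

\medskip\noindent\textbf{Queries.}
Since $m_L=1$, the graph $G_L$ has $\Ot(1)$ vertices and routes. Dijkstra's algorithm computes $d_L(u,v)$ in time $\Ot(1)$, and the routes on the path it finds form the reported walk.
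\end{proof}

\end{document}
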